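\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\out}{\mathsf{out}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\poly}{poly}

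\title{Explicit Codes At and Near the\\Generalized Singleton Bound for List Recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A code $C\subseteq\Sigma^n$ is $(\rho,\ell,L)$ list recoverable if, whenever $\ell$ candidate symbols are given at each coordinate, at most $L$ codewords use a candidate in at least $(1-\rho)n$ coordinates. Brakensiek, Chen, Putterman, and Zhang showed that the best rate of such a code over large alphabets is $R^*=\frac{L+1-\ell}{L}-\frac{L+1}{L}\rho$. Their codes are random, and they asked for explicit ones.

Our first result is an explicit code that meets their bound. It has rate at least $R^*-2/n$, over an alphabet whose size is doubly exponential in $\poly(n)$.

Our second result concerns alphabets of constant size. We construct explicit codes of rate $R$ that are $(1-R-\eps,\ell,L)$ list recoverable with
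\[
L=O\Big(\frac{\ell}{\eps}\log\Big(2+\frac R\eps\Big)\Big).
\]
The best previous explicit bound was $O(\frac{\ell}{\eps^2}\log\frac\ell\eps)$, and $L\ge(\ell-1)/\eps$ is necessary. Over constant alphabets we also reach rate $R^*/50$ for every $(\rho,\ell,L)$, whereas additive codes cannot guarantee any fixed fraction of $R^*$. One ingredient is an explicit $(r,O(r/\eps))$ subspace evasive set of rate $1-\eps$ for constant $r$ and $\eps$, which matches the probabilistic method.
\end{abstract}

\section{Introduction}

This paper is about constructing codes whose list recovery is as good as that of random codes. In list recovery, which was named by Guruswami and Indyk \cite{GI01}, the decoder receives several candidates for each symbol. A code $C\subseteq\Sigma^n$ is \emph{$(\rho,\ell,L)$ list recoverable} if for all $S_1,\dots,S_n\subseteq\Sigma$ of size at most $\ell$,
\[
\big|\{c\in C:\ c_i\in S_i\text{ for at least }(1-\rho)n\text{ indices }i\}\big|\le L.
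\]
List decoding is the case $\ell=1$. The \emph{rate} of $C$ is $\frac1n\log_{|\Sigma|}|C|$.

The best possible rate over large alphabets is now known. Following work on list decoding \cite{ST20} and an upper bound of Goldberg, Shangguan, and Tamo \cite{GST24}, it was determined by Brakensiek, Chen, Putterman, and Zhang \cite[Theorem 1.2]{BCPZ26}. For $L\ge\ell\ge1$, put
\begin{equation}\label{eq:Rstar}
R^*=R^*(\rho,\ell,L)=\frac{L+1-\ell}{L}-\frac{L+1}{L}\rho .
\end{equation}
They proved that long $(\rho,\ell,L)$ list-recoverable codes of rate $R^*-\eps$ exist over large constant alphabets, and that rate $R^*+\eps$ is impossible. This is the \emph{generalized Singleton bound} for list recovery.

Their codes are obtained by deleting words from a random code, so they come with no efficient encoder. We call a family of codes \emph{explicit} if it has a deterministic encoder running in time $\poly(n\log|\Sigma|)$, including all preprocessing. As in \cite{BCPZ26}, the parameters $\rho,\ell,L,R,\eps$ are constants. The following is essentially \cite[Question 1.3]{BCPZ26}.

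\begin{question}\label{q:exact}
Do explicit codes attain the rate $R^*$?
\end{question}

Our first result says that they do once the alphabet is large enough in terms of $n$.

\begin{theorem}[Informal, see Corollary~\ref{cor:exact}]\label{thm:exact-intro}
Let $R^*(\rho,\ell,L)>0$. For every $n>1/R^*$ and every $e\ge 2^{n^{O(L)}}$, there is an explicit $(\rho,\ell,L)$ list-recoverable code of length $n$ and rate at least $R^*-2/n$ over an alphabet of size $2^e$.
\end{theorem}

One usually wants an alphabet that does not grow with $n$. The most studied regime is near capacity, where the rate is $R$ and the radius is $1-R-\eps$. There the generalized Singleton bound forces $L\ge(\ell-R-\eps)/\eps\ge(\ell-1)/\eps$, and random codes have $L=O(\ell/\eps)$.

\begin{question}\label{q:const}
How close to the generalized Singleton bound can explicit codes over a constant alphabet come?
\end{question}

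The best previous explicit list size, over any alphabet, is $O(\frac{\ell}{\eps^2}\log\frac{\ell}{\eps})$. It is due to Brakensiek, Chen, Cheraghchi, Goyal, Guruswami, Putterman, and Zhang \cite{BCC26}. Our main result saves a factor of $1/\eps$ and makes the dependence on $\ell$ linear.

\begin{theorem}[Informal, see Theorem~\ref{thm:main} and Corollary~\ref{cor:alg}]\label{thm:main-intro}
For all $R,\eps>0$ with $R+\eps\le1$ and all $\ell\ge1$, there are explicit codes of rate at least $R$ over a constant alphabet that are $(1-R-\eps,\ell,L)$ list recoverable with
\[
L=O\Big(\frac\ell\eps\log\Big(2+\frac R\eps\Big)\Big).
\]
The implied constant is absolute, and the list can be found in randomized polynomial time.
\end{theorem}

Theorem~\ref{thm:main-intro} says nothing when $L$ is close to $\ell$. The next result covers all parameters and loses a constant factor in the rate.

\begin{theorem}[Informal, see Corollary~\ref{cor:fraction}]\label{thm:fraction-intro}
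Whenever $R^*(\rho,\ell,L)>0$, there are explicit $(\rho,\ell,L)$ list-recoverable codes of rate at least $R^*/50$ over a constant alphabet.
\end{theorem}

We do not obtain rate $R^*-\eps$ and a constant alphabet at the same time, and we do not know how to remove the logarithm from Theorem~\ref{thm:main-intro}. Our constant alphabets are also much larger than those of random codes.

\subsection{Earlier Explicit Constructions}

\paragraph{Additive codes.}
Folded Reed--Solomon codes were the first explicit codes shown to be list recoverable up to radius $1-R-\eps$ \cite{GR08}. Their best analyses use the subspace design property \cite{GX13,GK16}, which gives $L\le(\ell/(R+\eps))^{O(1+R/\eps)}$ \cite{BCDZ26a}. Goyal, Guruswami, and Hsieh \cite{GGH26} obtained this property over constant alphabets from the construction of Alon, Edmonds, and Luby (AEL) \cite{AEL95}. All of these codes are additive, and additive codes must have $L\ge\ell^{\Omega(R/\eps)}$ \cite{CZ25,LMS25,LS25}.

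\paragraph{Subspace evasive sets.}
A subset of $\F^n$ is \emph{$(r,c)$ subspace evasive} if it has at most $c$ points in each linear subspace of dimension $r$. In a subspace design code the output list has rank $O(\ell/\eps)$. Guruswami \cite{Gur11} proposed shortening low-rank lists by drawing the messages from an evasive set. Random sets of rate $1-\eps$ have $c=O(r/\eps)$. Explicit sets had $c$ exponential in $r$ \cite{DL12,BS14} until \cite{BCC26} achieved $c=O(\frac r\eps\min(r,\log\frac r\eps))$, which gives the list size quoted above. They ask whether $O(r/\eps)$ can be reached explicitly \cite[Question 1]{BCC26}. For constant $r$ and $\eps$, which is the setting of their main theorem, it can.

\begin{theorem}[Informal, see Corollary~\ref{cor:evasive}]\label{thm:evasive-intro}
Fix a finite field $\F$, $r\ge1$ and $\eps\in(0,1)$. For all large $n$ there is an explicit $(r,r/\eps+r)$ subspace evasive set in $\F^n$ of size at least $|\F|^{(1-\eps)n}$.
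\end{theorem}

Used in Guruswami's reduction, Theorem~\ref{thm:evasive-intro} gives only $L=O(\ell/\eps^2)$. Theorem~\ref{thm:main-intro} needs a different reduction.

\subsection{Relation to the AEL Barrier}

The second main theorem of \cite{BCPZ26} extends the $\ell^{\Omega(R/\eps)}$ lower bound to a broad class of AEL constructions. It applies to analyses that hold for every choice of inner encoder, when the outer code either is additive of rate at least $1-2\eps$ or has rate at least $1-\ell^{-1/\eps}$.

The codes of Theorem~\ref{thm:main-intro} are AEL codes, and they take two of the four ways around the barrier listed in \cite{BCPZ26}. The outer code is non-additive with redundancy $\Theta(\eps/(R+\eps))$, and the proof uses the fact that the inner encoder is a matrix multiplication.

\section{Technical Overview}

\subsection{Meeting the Bound Exactly}

Take $\ell=L=2$. To meet the bound with about $q^k$ codewords over a field $\K$ of size $q$, it is enough that any three codewords show at least $3n-2k$ distinct symbols in total, counted coordinate by coordinate. Our codewords are $(y,h(y))$, where $h\colon\K^k\to\K^{n-k}$ is a quadratic map.

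Suppose three codewords show only $\sigma$ symbols. They impose $3(n-k)$ independent linear conditions on the coefficients of $h$, and these conditions are described by $\sigma$ field elements. If $\sigma<3(n-k)$, the coefficients must satisfy a polynomial equation over $\F_2$ whose degree does not depend on $q$. We prevent this by taking the coefficients to be rapidly growing powers of a generator of $\K$.

If $\sigma<3(n-k)+k$, the same count gives an equation between the coefficients and the first message $y$. These equations can be computed, and the encoder skips the few messages that satisfy one. This step replaces the random deletion in \cite{BCPZ26}.

The argument bounds the dimension of the $\F_2$-span of the symbols, which is stronger than bounding their number. With a constant number of very long symbols, this gives Theorem~\ref{thm:evasive-intro}.

\subsection{Constant Alphabets}

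Think of $R$ as $1/2$, and measure information in units of one codeword. We can afford a nonlinear hash of length $\eps$. A list of $m$ codewords then satisfies $\eps m$ units of constraints, while the input lists contain only $O(\ell)$ units of information. This is why one expects $m=O(\ell/\eps)$. The reduction to evasive sets remembers only that the list has rank $O(\ell/\eps)$. A general subspace of that dimension contains $\ell/\eps$ units, and this is where the second factor of $1/\eps$ is lost.

\paragraph{Encoding on the left, hashing on the right.}
We split the message into matrices $X_1,\dots,X_n$ of constant size, placed on the left vertices of an expander. The $j$-th edge at $u$ carries the code symbol $A_jX_u$. For almost every $u$, the rows of $X_u$, taken over the \emph{whole} list, lie in the span of the rows that occur in the input lists. So locally the list contains only $O(\ell)$ units.

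Hashing each $X_u$ separately would fail, because many members of the list can share the same $X_u$. We therefore use the expander a second time. We put $X_uB_j$ on the $j$-th edge at $u$, and hash the \emph{view} that each right vertex collects. Multiplying on the right preserves all linear relations among rows, so a view also contains only $O(\ell)$ units relative to its size. If the views together are $\Delta$ times as long as the message, a typical view takes $O(\Delta\ell/\eps)$ values on the list. The idea of appending hashes of the symbols of a subspace design code is from \cite{BCC26}. What we add is a choice of that code which respects the input lists.

\paragraph{Separating the list.}
It remains to show that a typical view takes at least $m/2$ values. The views form a subspace design of rate about $1/\Delta$, and the Brascamp--Lieb inequality of \cite{BCDZ26a} shows that $\Delta=O(\log m)$ is enough. This would cost a factor of $\log(\ell/\eps)$.

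We prove that $\Delta=O(\log t)$ is enough if every subset $Q$ of the list has rank at least $|Q|/t$. Theorem~\ref{thm:evasive-intro} provides this with $t=O(1/\eps)$. For the proof, sample $O(\log t)$ views and join two messages if they collide in one of them. If collisions are frequent, small components keep merging and few remain. The list is then spanned by a few representatives and a few small kernels, which contradicts its large rank.

\subsection*{AI Disclosure}
This manuscript, including its proofs, was produced by an AI system.

\section{Explicit Codes Meeting the Generalized Singleton Bound}\label{sec:exact}

\subsection{Preliminaries}

Following \cite{BCPZ26}, the \emph{weight} of a finite set $P\subseteq\Sigma^n$ is
\[
\wt(P)=\sum_{i=1}^n\big(|P|-|\{c_i:c\in P\}|\big).
\]

\begin{lemma}[\cite{BCPZ26}]\label{lem:weight}
If $\wt(P)<LR^*n$ for every set $P$ of $L+1$ codewords of $C$, then $C$ is $(\rho,\ell,L)$ list recoverable.
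\end{lemma}
\begin{proof}
Suppose each word of $P$ agrees with $S_1,\dots,S_n$ in at least $(1-\rho)n$ places, and let $n_i$ of the words agree at coordinate $i$. That coordinate shows at most $\ell+|P|-n_i$ symbols. Hence $\wt(P)\ge\sum_i(n_i-\ell)\ge((L+1)(1-\rho)-\ell)n=LR^*n$.
\end{proof}

We also need a standard bound on the degree of an algebraic dependence.

\begin{lemma}\label{lem:ann}
Let $v\ge2$, $d\ge1$ and $\beta\ge(vd)^v$ be integers. Let $f_0,\dots,f_v$ be polynomials over a field $\F$ of degree at most $d$ in at most $v-1$ variables. There is a nonzero $F\in\F[Z_1,\dots,Z_v]$ with individual degrees less than $\beta$ such that
\[
F\big(f_1(x)/f_0(x),\dots,f_v(x)/f_0(x)\big)=0
\]
for every point $x$ over an extension of $\F$ with $f_0(x)\ne0$. It can be found with $\beta^{O(v)}$ field operations.
\end{lemma}
\begin{proof}
The $\beta^v$ products $\prod_{i=1}^v f_i^{w_i}f_0^{\beta-1-w_i}$, for $w\in\{0,\dots,\beta-1\}^v$, have degree less than $vd\beta$. They lie in a space of dimension at most $(vd\beta)^{v-1}<\beta^v$, so Gaussian elimination finds a nontrivial linear relation $(c_w)$ among them. Put $F=\sum_wc_wZ^w$. Evaluating the relation at $x$ and dividing by $f_0(x)^{v(\beta-1)}$ gives the claim.
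\end{proof}

\subsection{An Explicit Generic Map}

Let $\F$ be a fixed finite field and let $\K=\F(\theta)$ be an extension of degree $e$. It can be constructed in deterministic time $\poly(e)$ \cite{Sho90}. For a set $P$ of vectors over $\K$, let $\rk(P)$ be the dimension of the $\F$-span of $P$. Let $\edim(P)$ be the dimension of the $\F$-subspace of $\K$ spanned by \emph{all entries of all vectors} in $P$. The entries of a basis span all other entries, so
\begin{equation}\label{eq:edim-rk}
\edim(P)\le d\cdot\rk(P)\qquad\text{for }P\subseteq\K^d.
\end{equation}

\begin{definition}
A map $h\colon\K^a\to\K^b$ is \emph{$m$-generic} if every set $P$ of at most $m$ points of its graph $\{(y,h(y)):y\in\K^a\}$ satisfies $\edim(P)\ge b|P|$.
\end{definition}

Fix $a,b\ge1$ and $m\ge2$. Let $\cM$ be the set of monomials of degree at most $m-1$ in $a$ variables, and put
\[
N=b|\cM|,\qquad \beta=\big((N+a)m^2\big)^{N+a}.
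\]
Define $h=(h_1,\dots,h_b)$ by $h_\nu(y)=\sum_{\mu\in\cM}\xi_{\nu,\mu}\,\mu(y)$, where the $N$ coefficients $\xi=(\xi_{\nu,\mu})$ are
\[
\theta,\ \theta^{\beta},\ \theta^{\beta^2},\ \dots,\ \theta^{\beta^{N-1}}
\]
in some fixed order.

\begin{theorem}\label{thm:generic}
Suppose $e\ge\beta^N$.
\begin{enumerate}
\item[(i)] The map $h$ is $m$-generic.
\item[(ii)] There is a nonzero $\Phi\in\K[Y_1,\dots,Y_a]$, of degree bounded independently of $e$, with the following property. If $P$ consists of at most $m$ points of the graph of $h$, and some $(y,h(y))\in P$ has $\Phi(y)\neq0$, then $\edim(P)\ge b|P|+a$.
\end{enumerate}
\end{theorem}

\begin{remark}
Replacing generic coefficients by rapidly growing ones goes back at least to Strassen \cite{Str74}. A similar device gives explicit list-decodable Reed--Solomon codes over very large fields \cite{ST20}. Random polynomials over an extension field were used to sample evasive sets in \cite{Gur11}.
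\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
By uniqueness of base-$\beta$ expansions, distinct monomials in $\xi$ with individual degrees less than $\beta$ are powers of $\theta$ with distinct exponents less than $\beta^N\le e$. Therefore:
\begin{equation}\label{eq:indep}
\text{no nonzero polynomial over $\F$ with individual degrees less than $\beta$ vanishes at $\xi$.}
\end{equation}

Let $P=\{(y_i,h(y_i)):i\in[j]\}$, where $1\le j\le m$ and the $y_i$ are distinct. Put $\sigma=\edim(P)$, and let $\tau=(\tau_1,\dots,\tau_\sigma)$ be a basis of the span of the entries. Then $y_i=\Lambda_i(\tau)$ and $h(y_i)=\Lambda'_i(\tau)$ for tuples $\Lambda_i,\Lambda_i'$ of linear forms with coefficients in $\F$.

For each $i$, some product of $j-1$ affine functions is nonzero at $y_i$ and vanishes at the other $y_{i'}$. So the matrix $(\mu(y_i))_{i\in[j],\mu\in\cM}$ has rank $j$. Choose $J\subseteq\cM$ indexing an invertible $j\times j$ submatrix. We call $(j,\sigma,\Lambda,\Lambda',J)$ the \emph{shape} of $P$. Since $\sigma\le(a+b)m$, the number of possible shapes is at most
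\begin{equation}\label{eq:shapes}
m\cdot\big((a+b)m+1\big)\cdot|\F|^{((a+b)m)^2}\cdot2^N.
\end{equation}

For each $\nu\in[b]$ we have the linear system
\[
\sum_{\mu\in J}\xi_{\nu,\mu}\,\mu(\Lambda_i(\tau))=\Lambda'_{i,\nu}(\tau)-\sum_{\mu\notin J}\xi_{\nu,\mu}\,\mu(\Lambda_i(\tau))\qquad(i\in[j]).
\]
Let $x$ consist of $\tau$ and the $\xi_{\nu,\mu}$ with $\mu\notin J$. It has $N+\sigma-bj$ coordinates. Put $f_0(x)=\det(\mu(\Lambda_i(\tau)))_{i\in[j],\mu\in J}$. This value is nonzero, and the polynomial $f_0$ has degree at most $m(m-1)$.

By Cramer's rule, each $\xi_{\nu,\mu}$ with $\mu\in J$ equals $f(x)/f_0(x)$ for a polynomial $f$ of degree at most $m^2$. The other coordinates of $\xi$, and those of $y_1$, are linear in $x$, so they have this form too. All these polynomials have coefficients in $\F$ and depend only on the shape.

If $\sigma<bj$, then $x$ has at most $N-1$ coordinates. Lemma~\ref{lem:ann} with $v=N$ and $d=m^2$ then contradicts \eqref{eq:indep}. This proves (i).

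If $\sigma<bj+a$, then $x$ has at most $N+a-1$ coordinates. Lemma~\ref{lem:ann} with $v=N+a$ gives a nonzero $F$, depending only on the shape, with $F(\xi,y_1)=0$. View $F$ as a polynomial in its last $a$ variables and apply \eqref{eq:indep} to a nonzero coefficient. This shows that $F(\xi,Y)\in\K[Y]$ is nonzero. Both the construction of $F$ and this conclusion apply to every shape with $\sigma<bj+a$, whether or not some $P$ has that shape.

Let $\Phi$ be the product of the polynomials $F(\xi,Y)$ over all these shapes. Then $\edim(P)<b|P|+a$ implies $\Phi(y_1)=0$. Any point of $P$ may be listed first, so (ii) follows.
\end{proof}

\subsection{Optimal Codes and Evasive Sets}

\begin{corollary}\label{cor:exact}
There is an absolute constant $c$ such that the following holds for all $n>k\ge1$, $L\ge1$ and $q=2^e$ with $e\ge2^{n^{cL}}$. There is a code $C\subseteq\F_q^n$ with $|C|\ge q^k/2$, encodable in deterministic time $\poly(e)$, such that
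\[
\wt(P)\le(|P|-1)k\qquad\text{for all }P\subseteq C\text{ with }1\le|P|\le L+1.
\]
In particular, $C$ is $(\rho,\ell,L)$ list recoverable whenever $k<R^*(\rho,\ell,L)\,n$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:generic} with $\F=\F_2$, $a=k$, $b=n-k$ and $m=L+1$. The code will consist of words $(y,h(y))$ with $\Phi(y)\ne0$. For a nonempty set $P$ of at most $L+1$ such words,
\[
\sum_{i=1}^n|\{c_i:c\in P\}|\ \ge\ \edim(P)\ \ge\ (n-k)|P|+k.
\]
This is the claimed bound on $\wt(P)$, and Lemma~\ref{lem:weight} gives list recoverability.

We turn to the encoder. Here $N\le n^{L+1}$, so $\beta^{N+a}$ and \eqref{eq:shapes} are at most $2^{n^{O(L)}}$. The same bound then holds for $\beta'=\deg\Phi$ and for the number of operations in $\K$ needed to write out $\Phi$. For large $c$, all these quantities are at most $e$.

A message is a tuple $(w_1,\dots,w_k)\in[q-\beta']^k$. We choose $y_1,\dots,y_k\in\K$ in turn, keeping $\Phi$ nonzero under each substitution. At step $i$, view $\Phi(y_1,\dots,y_{i-1},Y_i,\dots,Y_k)$ as a polynomial in $Y_{i+1},\dots,Y_k$, and take its first nonzero coefficient in $\K[Y_i]$. This coefficient has at most $\beta'$ roots, which in characteristic two can be found in deterministic time $\poly(\beta',e)$ \cite{Ber70}. Let $y_i$ be the $w_i$-th non-root in lexicographic order.

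The map $w\mapsto y$ is injective and $\Phi(y)\ne0$. Hence $|C|=(q-\beta')^k\ge q^k(1-k\beta'/q)\ge q^k/2$.
\end{proof}

Taking $k=\lceil R^*n\rceil-1$ proves Theorem~\ref{thm:exact-intro}. For comparison, no $(\rho,\ell,L)$ list-recoverable code has $q^{R^*n+5L}$ codewords \cite[Theorem 3.2]{BCPZ26}.

\begin{definition}
A finite set $P$ of vectors is \emph{$t$-evasive} if $|Q|\le t\cdot\rk(Q)$ for all $Q\subseteq P$.
\end{definition}

\begin{corollary}\label{cor:evasive}
Fix $\F$ and integers $t,m\ge2$. For all large $e$ there is an explicit set $\cE\subseteq\F^{te}$ of size $|\F|^{(t-1)e}$ in which every subset of size at most $m$ is $t$-evasive.
\end{corollary}
\begin{proof}
Let $\cE\subseteq\K^t\cong\F^{te}$ be the graph of $h$ with $a=t-1$ and $b=1$. If $Q\subseteq\cE$ and $|Q|\le m$, then $|Q|\le\edim(Q)\le t\cdot\rk(Q)$ by Theorem~\ref{thm:generic}(i) and \eqref{eq:edim-rk}.
\end{proof}

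Theorem~\ref{thm:evasive-intro} follows by taking $t=\lfloor1/\eps\rfloor+1$, $m=tr+1$ and $e=\lfloor n/t\rfloor$, and padding with zeros.

\section{Collisions in Evasive Sets}\label{sec:collide}

From now on $\F=\F_2$. Expectations over an index are uniform.

\subsection{Preliminaries}

\begin{definition}[Subspace design \cite{GX13}]
Let $\gamma>0$. Linear maps $\pi_1,\dots,\pi_n$ on a vector space $V$ form a \emph{$(\gamma,m)$-design} if
\[
\E_i\dim(W\cap\ker\pi_i)\le\gamma\dim W
\]
for every subspace $W\subseteq V$ of dimension at most $m$.
\end{definition}

For a finite set $P\subseteq V$, write $\omega(P)=\E_i\big(|P|-|\pi_i(P)|\big)$. If the $\pi_i$ are the coordinate maps of a code, then $\omega(P)=\wt(P)/n$.

The next lemma is a consequence of the discrete Brascamp--Lieb inequality \cite{CDK13}, which was brought to list recovery in \cite{BCDZ26a}. We include a proof by the known doubling method (see \cite{GN14}, and \cite{Sun26} for finite fields).

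\begin{lemma}\label{lem:BL}
For a $(\gamma,m)$-design and $1\le|Q|\le m$, we have $\omega(Q)\le\gamma|Q|\ln|Q|$.
\end{lemma}
\begin{proof}
Let $H$ denote entropy in nats. For a random variable $X$ on the span of $Q$, put
\[
\Psi(X)=\E_iH(X\mid\pi_iX)-\gamma H(X)=(1-\gamma)H(X)-\E_iH(\pi_iX).
\]
By compactness we may choose a maximizer $X$ of $\Psi$ that has the largest entropy among all maximizers. Let $X'$ be an independent copy and let $Z=X+X'$. Then
\[
2H(X)=H(Z)+H(X\mid Z),\qquad 2H(\pi_iX)\ge H(\pi_iZ)+H(\pi_iX\mid Z).
\]
So $2\Psi(X)\le\Psi(Z)+\E_{z\sim Z}\Psi(X\mid Z=z)\le\Psi(Z)+\Psi(X)$, and $Z$ is also a maximizer.

It follows that $H(Z)\le H(X)=H(Z\mid X')$, so $Z$ is independent of $X'$. Thus $X+x$ has the same law for every $x$ in the support of $X$. This forces $X$ to be uniform on a coset of the subspace $U$ generated by the differences of its support. Hence
\[
\max\Psi=\big(\E_i\dim(U\cap\ker\pi_i)-\gamma\dim U\big)\ln2\le0.
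\]

Now let $X$ be uniform on $Q$, and let $s_1,s_2,\dots$ be the sizes of the fibers of $\pi_i$ on $Q$. Then $|Q|-|\pi_i(Q)|=\sum_p(s_p-1)\le\sum_ps_p\ln s_p=|Q|\,H(X\mid\pi_iX)$. Average over $i$ and use $\Psi(X)\le0$.
\end{proof}

\subsection{A Linear Bound on Collisions}

For evasive sets, the factor $\ln|Q|$ can be replaced by one that does not depend on the size of the set.

\begin{theorem}\label{thm:collide}
Let $\pi_1,\dots,\pi_n$ be a $(\gamma,m)$-design on $V$ and let $t\ge1$. Every $t$-evasive set $P\subseteq V$ with $1\le|P|\le m$ satisfies
\[
\omega(P)\le8\gamma\ln(8t)\cdot(|P|-1).
\]
\end{theorem}

\begin{remark}
The logarithm is needed. Let $P=\F^d\times\{1\}$, and for $i\in[d]$ let $\pi_i$ erase coordinate $i$. These maps form a design with $\gamma=1/d$, the set $P$ is $2^d$-evasive, and $\omega(P)=|P|/2$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:collide}]
Put $p=8\gamma\ln(8t)$. Since $\omega(P)\le|P|-1$ always holds, we may assume $p<1$. Let $P$ be a counterexample of minimum size, so $|P|\ge2$. Call a set \emph{small} if it has at most $8t$ elements. By Lemma~\ref{lem:BL}, a nonempty small set $Q\subseteq P$ has $\omega(Q)\le p|Q|/2$. As $|P|/2\le|P|-1$, the set $P$ itself is not small.

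\begin{claim}\label{cl:merge}
If $Q\subseteq P$ is nonempty and small, then $\Pr_i[\pi_i(Q)\cap\pi_i(P\setminus Q)\ne\varnothing]\ge p/2$.
\end{claim}
\begin{proof}
The set $P\setminus Q$ is nonempty and $t$-evasive, so by minimality it satisfies the theorem. By inclusion--exclusion,
\begin{align*}
\E_i|\pi_i(Q)\cap\pi_i(P\setminus Q)|&=\omega(P)-\omega(P\setminus Q)-\omega(Q)\\
&>p(|P|-1)-p(|P|-|Q|-1)-p|Q|/2=p|Q|/2.
\end{align*}
The intersection never has more than $|Q|$ elements, and the claim follows.
\end{proof}

Let $T=\lceil4\ln(8t)/p\rceil$. Since $\ln(8t)/p>1$, we have $T\le5\ln(8t)/p=5/(8\gamma)$. Sample $i_1,\dots,i_T\in[n]$ independently and uniformly. Let $\Gamma_j$ be the graph on $P$ in which two points are adjacent if they have the same image under one of $\pi_{i_1},\dots,\pi_{i_j}$. Let $N_j$ be the number of small components of $\Gamma_j$, so $N_0=|P|$.

Given $\Gamma_j$, Claim~\ref{cl:merge} shows that each small component is joined to another component in $\Gamma_{j+1}$ with probability at least $p/2$. A small component of $\Gamma_{j+1}$ is either a component of $\Gamma_j$ or a union of at least two small ones. So if $J$ small components are joined to others, then $N_{j+1}\le N_j-J/2$. Therefore
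\[
\E N_T\le(1-p/4)^T|P|\le\frac{|P|}{8t}.
\]
At most $|P|/(8t)$ components are not small. Thus $\Gamma_T$ has at most $|P|/(4t)$ components in expectation.

Let $W$ be the span of $P$ and let $r=\dim W$, so $|P|/t\le r\le m$. The space $W$ is spanned by one point from each component of $\Gamma_T$ together with the differences along edges. Each such difference lies in some $W\cap\ker\pi_{i_j}$. Taking expectations gives
\[
r\le\frac{|P|}{4t}+T\gamma r\le\frac r4+\frac{5r}8<r,
\]
a contradiction.
\end{proof}

\begin{corollary}\label{cor:fraction}
Let $R^*=R^*(\rho,\ell,L)>0$. There is an explicit infinite family of $(\rho,\ell,L)$ list-recoverable codes of rate at least $R^*/50$ over an alphabet that depends only on $\rho,\ell,L$.
\end{corollary}
\begin{proof}
By \cite[Theorem 1.1]{GGH26}, for all $m$ and $0<R_0<\gamma<1$ there is an explicit family of $\F_2$-additive codes of rate $R_0$, over a constant alphabet, whose coordinate maps form a $(\gamma,m)$-design. Take $R_0=R^*/24$, $\gamma=R^*/23$ and $m=L+1$.

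Restrict the messages to the set from Corollary~\ref{cor:evasive} with $t=2$, discarding one dimension if necessary. The rate becomes $R^*/48-o(1)$. By Theorem~\ref{thm:collide}, any $L+1$ codewords have weight at most $\frac{8\ln16}{23}LR^*n<LR^*n$. Now apply Lemma~\ref{lem:weight}.
\end{proof}

\begin{remark}
Additive codes cannot guarantee any fixed fraction of $R^*$, by a subset-sum argument like those in \cite{CZ25,LS25}. Split $[n]$ into $d$ nearly equal parts. A long additive code of rate above $1/d$ has linearly independent words $v_1,\dots,v_d$ such that $v_j$ vanishes on the $j$-th part. Their $2^d$ subset sums take at most $2^{d-1}$ values in each coordinate. So the code is not $(0,2^{d-1},2^d-1)$ list recoverable, although $R^*>1/2$ for these parameters.
\end{remark}

\section{Near-Optimal List Size over Constant Alphabets}\label{sec:main}

\subsection{Preliminaries}

We collect some known facts, with short proofs in the forms we use.

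\begin{lemma}\label{lem:design}
\leavevmode
\begin{enumerate}
\item[(i)] (Cf.\ \cite{BCDZ26b}.) If $\gamma\le1$ and $1\le k\le(\gamma s-m-3)D$, then some linear maps $\phi_1,\dots,\phi_D\colon\F^k\to\F^s$ form a $(\gamma,m)$-design.
\item[(ii)] A $(\gamma,m)$-design on $V$, applied componentwise, is a $(\gamma,m)$-design on $V^M$ for every $M$.
\item[(iii)] Let $\pi_1,\dots,\pi_n$ be a $(\gamma,m)$-design, let $|S_i|\le\ell$, and let $\alpha>\gamma$. If $|P|\le m$ and $\Pr_i[\pi_i(x)\in S_i]\ge\alpha$ for every $x\in P$, then $\rk(P)\le\ell/(\alpha-\gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Choose the maps uniformly and independently. If $\dim W=d\le m$, then $\dim(W\cap\ker\phi_j)\ge d_j$ with probability at most $2^{-d_j(s-m)}$. There are at most $2^{kd}$ choices of $W$ and $2^{dD}$ choices of $(d_j)$. The design property fails only if $\sum_jd_j>\gamma dD$ for some $W$. This has probability at most $\sum_{d\ge1}2^{d(k+D-\gamma D(s-m))}\le\sum_{d\ge1}4^{-d}<1$.

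(ii) Given $W\subseteq V^M$, let $W_c\subseteq V$ consist of the $c$-th components of those elements of $W$ whose first $c-1$ components vanish. Then $\dim W=\sum_c\dim W_c$. The same decomposition shows that the kernel of the componentwise map $\phi_j$ on $W$ has dimension at most $\sum_c\dim(W_c\cap\ker\phi_j)$. Average over $j$.

(iii) Let $x_1,\dots,x_r\in P$ be a basis of the span $W$ of $P$, and suppose $\pi_i$ sends $n_i$ of them into $S_i$. Then $\dim(W\cap\ker\pi_i)\ge n_i-\ell$. Averaging gives $\gamma r\ge\alpha r-\ell$.
\end{proof}

We need a generic map of constant size. Theorem~\ref{thm:generic} would do, but a union bound, as for the local evasive sets in \cite{BCC26}, gives a smaller alphabet.

\begin{lemma}\label{lem:local}
If $e\ge2((a+b)m)^2$ and $\K=\F_{2^e}$, then an $m$-generic map $h\colon\K^a\to\K^b$ exists.
\end{lemma}
\begin{proof}
Let $1\le j\le m$. At most $2^{e(bj-1)+((a+b)m)^2}$ sets $P\subseteq\K^{a+b}$ of size $j$ have $\edim(P)\le bj-1$: choose $bj-1$ spanning elements, and then the coefficients of each entry. Each such set lies in the graph of a uniformly random function with probability at most $2^{-ebj}$. The total failure probability is at most $m2^{((a+b)m)^2-e}<1$.
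\end{proof}

\paragraph{The AEL construction.}
Let $G$ be a $D$-regular bipartite graph on $[n]\cup[n]$ whose normalized second singular value is at most $\lambda$. Such graphs can be constructed in polynomial time for all large $n$, with $D=\Theta(\lambda^{-2})$ \cite{Alo21}. Write $G(u,j)$ for the $j$-th neighbor of the left vertex $u$. For $f\colon[n]\to[0,1]$ and $\zeta>0$, Chebyshev's inequality gives
\begin{equation}\label{eq:sample}
\Pr_u\big[\,|\E_jf(G(u,j))-\E_if(i)|>\zeta\,\big]\le\lambda^2/\zeta^2.
\end{equation}
Given linear maps $\phi_1,\dots,\phi_D$ on $V$, define maps $\phi_1^G,\dots,\phi^G_n$ on $V^n$ by
\[
\phi_i^G(x)=\big(\phi_j(x_u)\big)_{(u,j):\,G(u,j)=i}.
\]

\begin{lemma}[\cite{GGH26}]\label{lem:AEL}
Let $\cV\subseteq V^n$ be a subspace in which every nonzero element has at least $\delta n$ nonzero blocks. Suppose that $\phi_1,\dots,\phi_D$ form a $(\gamma,m)$-design and that
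\begin{equation}\label{eq:lambda}
2^{m^2}m^2\lambda^2<\delta\zeta^2.
\end{equation}
Then $\phi^G_1,\dots,\phi^G_n$ form a $(\gamma+\zeta,m)$-design on $\cV$.
\end{lemma}
\begin{proof}
Write $f_U(i)=\dim(U\cap\ker\phi^G_i)$, and let $W$ be a counterexample of minimum dimension. It is nonzero and has at most $2^{m^2}$ subspaces $U$. Apply \eqref{eq:sample} to each function $(f_W-f_U)/m$, with $\zeta/m$ in place of $\zeta$. By \eqref{eq:lambda}, there is a vertex $u$ such that $\overline W=\{x_u:x\in W\}$ is nonzero and
\[
\E_i(f_W-f_U)(i)\le\E_j(f_W-f_U)(G(u,j))+\zeta\qquad\text{for all subspaces }U\subseteq W.
\]
Take $U=\{x\in W:x_u=0\}$. For $i=G(u,j)$, the map $x\mapsto x_u$ sends $W\cap\ker\phi_i^G$ into $\overline W\cap\ker\phi_j$, with kernel $U\cap\ker\phi^G_i$. Hence
\[
\E_i(f_W-f_U)(i)\le\gamma\dim\overline W+\zeta\le(\gamma+\zeta)\dim\overline W.
\]
By minimality, $\E_if_U(i)\le(\gamma+\zeta)\dim U$. Adding the two bounds contradicts the choice of $W$.
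\end{proof}

\subsection{Output List Size Upper Bound}

\begin{theorem}\label{thm:main}
Let $R,\eps>0$ with $R+\eps\le1$, and let $\ell\ge1$. Put
\[
t=\Big\lceil\frac{10(R+\eps)}{\eps}\Big\rceil,\qquad\Delta=\lceil48\ln(8t)\rceil,\qquad L=\Big\lfloor\frac{120\,\Delta\ell}{\eps}\Big\rfloor.
\]
For all large $n$ there is an explicit $(1-R-\eps,\ell,L)$ list-recoverable code $C\subseteq\Sigma^n$ of rate at least $R$, where $|\Sigma|\le\exp(\exp(O(L^2)))$.
\end{theorem}

\begin{proof}
Let $m=L+1$ and $\zeta=\min(\eps/5,1/\Delta)$.

\paragraph{Ingredients.}
We choose the following objects in order. Those of constant size are found by exhaustive search.
\begin{itemize}
\item \emph{A binary code.} Let $C_\out\subseteq\F^n$ be an explicit linear code of rate at least $1-1/t$ and relative distance at least $\delta=t^{-O(1)}$, decodable from a $\delta/4$ fraction of errors in polynomial time. Concatenated codes suffice \cite{For66}. For each $M$, let $\cV_M$ be the space of tuples $X=(X_u)_{u\in[n]}$ of $k\times M$ matrices such that, for each matrix position, the $n$ entries in that position form a word of $C_\out$. (The integer $k$ is fixed below.) Then $\dim\cV_M=kM\dim C_\out$, and nonzero elements have at least $\delta n$ nonzero blocks.

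\item \emph{An expander.} Let $G$ be $D$-regular with $\lambda$ satisfying \eqref{eq:lambda}. We may take $10/\eps\le D\le2^{O(m^2)}$.

\item \emph{Left multipliers.} Let $s=\lceil10(m+3+t\Delta)/\eps\rceil$. Let $k$ be a multiple of $t\Delta$ such that $\kappa=k/(sD)$ lies in $[R+0.4\eps,\,R+0.5\eps]$. By Lemma~\ref{lem:design}(i) and (ii), there are $A_1,\dots,A_D\in\F^{s\times k}$ such that the maps $\phi_j(Y)=A_jY$ form an $(R+0.6\eps,m)$-design on matrices with $k$ rows and any fixed number of columns.

\item \emph{A hash.} Let $b=kD/(t\Delta)$. Let $e$ be the least multiple of $t\Delta$ with $e\ge2((kD+b)m)^2$, and identify $\F^e$ with $\K=\F_{2^e}$. Let $h\colon\K^{kD}\to\K^b$ be $m$-generic (Lemma~\ref{lem:local}).

\item \emph{Right multipliers.} Let $M=De/\Delta$, which is a multiple of $t$. Since $e/\Delta\ge m+3$, Lemma~\ref{lem:design}(i) and (ii) give $B_1,\dots,B_D\in\F^{M\times e}$ such that the maps $\psi_j(X)=XB_j$ form a $(2/\Delta,m)$-design on $\F^{k\times M}$.

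\item \emph{An evasive set.} For large $n$, Corollary~\ref{cor:evasive} gives an explicit $\cE\subseteq\cV_M$ with $\log_2|\cE|=(1-1/t)\dim\cV_M$ whose subsets of size at most $m$ are $t$-evasive.
\end{itemize}

\paragraph{Construction.}
For $X\in\cV_M$, the \emph{view} $\psi^G_i(X)$ consists of $D$ matrices of size $k\times e$. We read its $kD$ rows as a vector in $\K^{kD}$. Define
\[
z(X)=\big(h(\psi^G_i(X))\big)_{i\in[n]}\in(\K^b)^n.
\]
The space $(\K^b)^n$ has $\F$-dimension $nbe=nkM/t\le\dim\cV_{2M/t}$, so we may fix a linear injection $\iota\colon(\K^b)^n\to\cV_{2M/t}$. Let $Y(X)\in\cV_{M+2M/t}$ be obtained by placing each block of $\iota(z(X))$ to the right of the corresponding block of $X$. The code is
\[
C=\big\{\big(\phi^G_1(Y(X)),\dots,\phi^G_n(Y(X))\big):X\in\cE\big\}.
\]
It can be encoded in polynomial time, and each symbol has $DsM(1+2/t)\le2^{O(m^2)}$ bits. By Lemma~\ref{lem:AEL},
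\begin{align}
&\text{the $\phi_i^G$ form an $(R+0.8\eps,m)$-design on $\cV_{M+2M/t}$,}\label{eq:phi}\\
&\text{the $\psi_i^G$ form a $(3/\Delta,m)$-design on $\cV_M$.}\label{eq:psi}
\end{align}
Since $R+0.8\eps<1$, \eqref{eq:phi} shows that distinct $X$ give distinct codewords. The rate is therefore at least
\[
\kappa\cdot\frac{(1-1/t)^2}{1+2/t}\ \ge\ \kappa-\frac{4\kappa}t\ \ge\ R+0.4\eps-\frac{4(R+\eps)}{t}\ \ge\ R.
\]

\paragraph{List size.}
Suppose that $S_1,\dots,S_n$ have size at most $\ell$, and that $P\subseteq\cE$ is a set of $m$ messages whose codewords each agree with these lists in at least $(R+\eps)n$ coordinates. We bound $\E_i|\psi_i^G(P)|$ from above and from below.

For a left vertex $u$, let $W_u\subseteq\F^M$ be the span of all rows of all the matrices $X_u$ with $X\in P$.

\begin{claim}\label{cl:rows}
$\E_u\dim W_u\le2\ell sD$.
\end{claim}
\begin{proof}
Call $u$ \emph{good} if each of the $m$ codewords agrees with the lists on at least $(R+0.8\eps)D$ of the neighbors of $u$. By \eqref{eq:sample} and \eqref{eq:lambda}, the fraction of vertices that are not good is at most $m\lambda^2/\zeta^2\le1/m$. Each of these has $\dim W_u\le mk$, so together they contribute at most $k\le sD$ to the average.

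Let $u$ be good. For each $j\in[D]$, every symbol in $S_{G(u,j)}$ assigns a matrix with $s$ rows to the edge $(u,j)$. Keep the first $M$ columns of these matrices, and let $W'$ be the span of all their rows over all $j$. Then $\dim W'\le\ell sD$.

Fix $X\in P$, and let $J$ be the set of $j$ for which the codeword of $X$ agrees with $S_{G(u,j)}$. For $j\in J$, the rows of $A_jX_u$ lie in $W'$. A nonzero vector is killed by at most $(R+0.6\eps)D<|J|$ of the $A_j$. So the matrix obtained by stacking the $A_j$ with $j\in J$ has a left inverse, and the rows of $X_u$ lie in $W'$ as well. As $W'$ does not depend on $X$, we get $\dim W_u\le\ell sD$.
\end{proof}

\begin{claim}\label{cl:upper}
$\E_i|\psi^G_i(P)|\le60\Delta\ell/\eps$.
\end{claim}
\begin{proof}
Fix $i$ and write $Q_i=\psi_i^G(P)\subseteq\K^{kD}$. Each entry of a vector in $Q_i$ is a row of some $X_uB_j$ with $G(u,j)=i$, so it lies in $W_uB_j$. Hence
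\[
\edim(Q_i)\le\sum_{(u,j):\,G(u,j)=i}\dim W_u,
\]
and Claim~\ref{cl:rows} gives $\E_i\edim(Q_i)\le2\ell sD^2$.

By \eqref{eq:phi} and Lemma~\ref{lem:design}(iii), the set $\{Y(X):X\in P\}$ has rank at most $5\ell/\eps$. Since $\iota$ is a linear injection, the same bound holds for $\{z(X):X\in P\}$, and so for its projection $h(Q_i)\subseteq\K^b$. By \eqref{eq:edim-rk}, $\edim(h(Q_i))\le5b\ell/\eps$.

As $h$ is $m$-generic and $|Q_i|\le m$,
\[
b\,|Q_i|\le\edim\big(\{(y,h(y)):y\in Q_i\}\big)\le\edim(Q_i)+\edim(h(Q_i)).
\]
Divide by $b=kD/(t\Delta)$ and average over $i$. Using $t\le11(R+\eps)/\eps$ and $\kappa\ge0.4(R+\eps)$, we obtain
\[
\E_i|Q_i|\le\frac{2\ell t\Delta}{\kappa}+\frac{5\ell}\eps\le\frac{55\Delta\ell}{\eps}+\frac{5\ell}{\eps}\le\frac{60\Delta\ell}\eps.\qedhere
\]
\end{proof}

On the other hand, $P$ is $t$-evasive. By \eqref{eq:psi} and Theorem~\ref{thm:collide},
\[
\E_i|\psi^G_i(P)|\ge m-\frac{24\ln(8t)}{\Delta}(m-1)\ge\frac m2.
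\]
With Claim~\ref{cl:upper}, this gives $m\le120\Delta\ell/\eps$, which contradicts $m=L+1$.
\end{proof}

Since $C$ is a subcode of an additive AEL code, a known algorithm recovers the list.

\begin{fact}[Srivastava and Tulsiani \cite{ST25}]\label{fact:ST}
Consider an AEL code whose outer code is uniquely decodable from a $\delta_{\mathsf{dec}}$ fraction of errors, and whose inner code has relative distance $\delta_{\mathsf{in}}$ and is $(\delta_{\mathsf{in}}-\eps',\ell,K)$ list recoverable. Suppose $\lambda\le(\eps'\delta_{\mathsf{dec}}/(250\ell K))^2$, and treat all parameters except $n$ as constants. Then the code can be list recovered to radius $\delta_{\mathsf{in}}-2\eps'$ from input lists of size $\ell$ in randomized time $\widetilde O(n)$, plus $O(1)$ calls to the outer decoder.
\end{fact}

\begin{corollary}\label{cor:alg}
The codes in Theorem~\ref{thm:main} can be chosen so that list recovery to radius $1-R-\eps$ takes randomized polynomial time.
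\end{corollary}
\begin{proof}
The code $C$ lies in the AEL code with outer code $\cV_{M+2M/t}$ and inner encoder $Y\mapsto(A_jY)_{j\in[D]}$. The outer code is decoded one matrix position at a time, so $\delta_{\mathsf{dec}}=\delta/4$.

The design property and the Singleton bound give $1-R-0.6\eps\le\delta_{\mathsf{in}}\le1-\kappa+1/D\le1-R-0.3\eps$. Define $\eps'$ by $\delta_{\mathsf{in}}-2\eps'=1-R-\eps$. Then $\eps'\ge0.2\eps$ and $\delta_{\mathsf{in}}-\eps'\le1-R-0.65\eps$. By Lemma~\ref{lem:design}(iii), an inner list at this radius has rank at most $20\ell/\eps<m$, so we may take $K=2^m$.

These bounds do not depend on $D$. We can therefore choose $\lambda=2^{-O(m^2)}$ to satisfy both \eqref{eq:lambda} and Fact~\ref{fact:ST}. Run that algorithm, recover the outer word of each candidate by linear algebra, and keep the candidates whose outer word is $Y(X)$ for some $X\in\cE$. The last test takes polynomial time, because $\cE$ is the graph of an explicit map.
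\end{proof}

\begin{thebibliography}{BCDZ26b}
\small

\bibitem[AEL95]{AEL95} N. Alon, J. Edmonds, and M. Luby. Linear time erasure codes with nearly optimal recovery. In \emph{FOCS}, 1995.

\bibitem[Alo21]{Alo21} N. Alon. Explicit expanders of every degree and size. \emph{Combinatorica}, 41, 2021.

\bibitem[BCC$^+$26]{BCC26} J. Brakensiek, Y. Chen, M. Cheraghchi, R. Goyal, V. Guruswami, A. Putterman, and Z. Zhang. Explicit subspace evasive sets via subspace designs. arXiv:2611.14909, 2026.

\bibitem[BCDZ26a]{BCDZ26a} J. Brakensiek, Y. Chen, M. Dhar, and Z. Zhang. Combinatorial bounds for list recovery via discrete Brascamp--Lieb inequalities. In \emph{STOC}, 2026.

\bibitem[BCDZ26b]{BCDZ26b} J. Brakensiek, Y. Chen, M. Dhar, and Z. Zhang. From random to explicit via subspace designs with applications to local properties and matroids. In \emph{STOC}, 2026.

\bibitem[BCPZ26]{BCPZ26} J. Brakensiek, Y. Chen, A. Putterman, and Z. Zhang. Bounds and limitations on codes achieving list recovery capacity. arXiv:2607.19576, 2026. To appear in \emph{SODA} 2027.

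\bibitem[Ber70]{Ber70} E. R. Berlekamp. Factoring polynomials over large finite fields. \emph{Math. Comp.}, 24, 1970.

\bibitem[BS14]{BS14} A. Ben-Aroya and I. Shinkar. A note on subspace evasive sets. \emph{Chic. J. Theor. Comput. Sci.}, 2014.

\bibitem[CDK$^+$13]{CDK13} M. Christ, J. Demmel, N. Knight, T. Scanlon, and K. Yelick. Communication lower bounds and optimal algorithms for programs that reference arrays, Part 1. arXiv:1308.0068, 2013.

\bibitem[CZ25]{CZ25} Y. Chen and Z. Zhang. Explicit folded Reed--Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. In \emph{STOC}, 2025.

\bibitem[DL12]{DL12} Z. Dvir and S. Lovett. Subspace evasive sets. In \emph{STOC}, 2012.

\bibitem[For66]{For66} G. D. Forney, Jr. \emph{Concatenated Codes}. MIT Press, 1966.

\bibitem[GGH26]{GGH26} R. Goyal, V. Guruswami, and J.-T. Hsieh. Explicit constant-alphabet subspace design codes. arXiv:2604.15218, 2026.

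\bibitem[GI01]{GI01} V. Guruswami and P. Indyk. Expander-based constructions of efficiently decodable codes. In \emph{FOCS}, 2001.

\bibitem[GK16]{GK16} V. Guruswami and S. Kopparty. Explicit subspace designs. \emph{Combinatorica}, 36(2), 2016.

\bibitem[GN14]{GN14} Y. Geng and C. Nair. The capacity region of the two-receiver Gaussian vector broadcast channel with private and common messages. \emph{IEEE Trans. Inf. Theory}, 60(4), 2014.

\bibitem[GR08]{GR08} V. Guruswami and A. Rudra. Explicit codes achieving list decoding capacity: error-correction with optimal redundancy. \emph{IEEE Trans. Inf. Theory}, 54(1), 2008.

\bibitem[GST24]{GST24} E. Goldberg, C. Shangguan, and I. Tamo. Singleton-type bounds for list-decoding and list-recovery, and related results. \emph{J. Combin. Theory Ser. A}, 203, 2024.

\bibitem[Gur11]{Gur11} V. Guruswami. Linear-algebraic list decoding of folded Reed--Solomon codes. In \emph{CCC}, 2011.

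\bibitem[GX13]{GX13} V. Guruswami and C. Xing. List decoding Reed--Solomon, algebraic-geometric, and Gabidulin subcodes up to the Singleton bound. In \emph{STOC}, 2013.

\bibitem[LMS25]{LMS25} M. Levi, J. Mosheiff, and N. Shagrithaya. Random Reed--Solomon codes and random linear codes are locally equivalent. In \emph{FOCS}, 2025.

\bibitem[LS25]{LS25} R. Li and N. Shagrithaya. Near-optimal list-recovery of linear code families. In \emph{APPROX/RANDOM}, 2025.

\bibitem[Sho90]{Sho90} V. Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.}, 54, 1990.

\bibitem[ST20]{ST20} C. Shangguan and I. Tamo. Combinatorial list-decoding of Reed--Solomon codes beyond the Johnson radius. In \emph{STOC}, 2020.

\bibitem[ST25]{ST25} S. Srivastava and M. Tulsiani. List decoding expander-based codes up to capacity in near-linear time. In \emph{FOCS}, 2025. arXiv:2504.20333.

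\bibitem[Str74]{Str74} V. Strassen. Polynomials with rational coefficients which are hard to compute. \emph{SIAM J. Comput.}, 3(2), 1974.

\bibitem[Sun26]{Sun26} H. Sun. Capacity of generic symmetric distributed linear computation: the geometry of relations. arXiv:2611.09636, 2026.

\end{thebibliography}
\end{document}
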